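\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{dfn}[thrm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\HH}{\mathbb H^1}
\newcommand{\W}{\mathbb W}
\newcommand{\bG}{\boldsymbol{G}}
\newcommand{\mS}{\mathcal S}
\newcommand{\mX}{\mathcal X}
\newcommand{\mV}{\mathcal V}
\newcommand{\bn}{\boldsymbol n}
\newcommand{\nabh}{\nabla^H}
\newcommand{\sx}{\sigma_H}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\oB}{\overline B}

\begin{document}

\begin{abstract}
We prove that in every Carnot group a $C^2$ stationary hypersurface has horizontal area at least $c\,r^{Q-1}$ in each ball of radius $r$ centered on it, where $Q$ is the homogeneous dimension. In Euclidean space this follows from the monotonicity formula, which is not available here. In the Heisenberg groups $\Hn$, $n\ge2$, we also prove a Harnack inequality, a gradient estimate and a Bernstein theorem: an entire minimal intrinsic graph is a vertical hyperplane if its growth is linear with a small constant, or if it is linear and the graph lies in a half-space. None of these results assumes stability or a minimizing property.
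\end{abstract}

\title[Area bounds and a Bernstein theorem without stability]{Area bounds in Carnot groups and a Bernstein theorem in the Heisenberg groups for minimal hypersurfaces which need not be perimeter minimizing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{\textbf{Introduction}}

The theory of minimal hypersurfaces in sub-Riemannian spaces has grown largely around the Bernstein problem. Danielli, Garofalo and Nhieu \cite{DGN} discovered that the entire $H$-minimal intrinsic graphs $x=y(at+b)$, $a>0$, in the first Heisenberg group $\HH$ are unstable. Thus not even a graph need minimize the horizontal perimeter. Stability turned out to be the right hypothesis in $\HH$, see \cite{BSV}, \cite{DGNP1}, \cite{DGNP2}, \cite{HRR}. In $\Hn$, $n\ge2$, rigidity fails even for minimizers: Giovannardi and Verzellesi \cite{GV} have recently found smooth non-planar minimizing entire intrinsic graphs. A positive result in $\mathbb H^2$, for stable hypersurfaces with additional structure, is in \cite{GPV}.

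About critical points which do not minimize, much less is known. In the classical theory the first thing one proves about them is the monotonicity formula. It shows that a minimal hypersurface has a definite amount of area in each ball centered on it, and height estimates, diameter estimates and Allard's theorem \cite{Al} all start from this fact. In the Heisenberg groups monotonicity is known only for special classes \cite{DGN3}, and its absence is singled out in \cite{GPV}, \cite{GV} as a principal obstruction in the subject. The inequalities of \cite{Mf} contain additional terms which depend on the hypersurface. For minimizers one obtains a lower area bound by comparison and the isoperimetric inequality, see for instance \cite{LR}. To our knowledge, no such bound was known for general minimal hypersurfaces in $\Hn$. Our main objective is to prove it, and we do so in every Carnot group.

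Let $\bG$ be a Carnot group of homogeneous dimension $Q$, with Carnot--Carath\'eodory balls $B_r(p)$, and put $B_r=B_r(0)$. By a \emph{hypersurface} $\mS$ in an open set $\Om\subset\bG$ we mean a proper $C^2$ immersion $F:M\to\Om$ of a manifold without boundary of codimension one. We write $\mS$ also for the image. We denote by $\bn$ and $d\sigma$ its Euclidean normal and area in exponential coordinates, and by $\sx$ its horizontal area, counted with multiplicity. Characteristic points are allowed.

\begin{dfn}\label{D:mc}
We say that $\mS$ has \emph{mean curvature at most} $\La\ge0$ if the first variation $\mV(\mX)=\frac{d}{d\la}\sx(F+\la\mX)\big|_{\la=0}$ satisfies
\[
|\mV(\mX)|\ \le\ \La\int_M|\langle\mX,\bn\rangle|\,d\sigma
\]
for every compactly supported $C^1$ vector field $\mX$ along $F$. When $\La=0$ we call $\mS$ \emph{stationary}.
\end{dfn}

If $\mS$ has no characteristic points, this means that its horizontal mean curvature $\mathcal H$ satisfies $|\mathcal H|\le\La$. We call $\mS$ \emph{$H$-minimal} if $\mathcal H=0$ at all non-characteristic points. In $\Hn$, $n\ge2$, every $H$-minimal hypersurface is stationary, see Lemma \ref{L:remov}.

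\begin{thrm}\label{T:area}
For every Carnot group $\bG$ there is $c>0$ with the following property. If $\mS$ is a hypersurface in $B_r(p)$ with mean curvature at most $\La$, and if $p\in\mS$ and $\La r\le1$, then
\begin{equation}\label{area}
\sx(\mS\cap B_r(p))\ \ge\ c\,r^{Q-1}.
\end{equation}
\end{thrm}

Two examples in $\HH$, with the conventions of Section \ref{S:prelim}, explain the form of this statement. The tubes $y^2+\eps^{-2}(t+xy/2)^2=\eps^2$ are $H$-minimal, since their horizontal normal is $\pm X_2$, and their area in $B_1$ is $O(\eps)$. So in $\HH$ one cannot replace stationarity by $H$-minimality. Next, the area of the plane $x=t$ in the gauge ball $(x^2+y^2)^2+16t^2<r^4$ is
\[
\frac12\int_{-r}^r\sqrt{r^4-y^4}\,\Big(1-\frac{y^2}{16}\Big)dy+O(r^7).
\]
Its quotient by $r^3$ is strictly decreasing for small $r$. So the literal analogue of the monotonicity formula for gauge balls is false. Theorem \ref{T:area} nevertheless gives several of its usual consequences.

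\begin{cor}\label{C:area}
There is $C=C(\bG)$ such that the following hold.
\begin{itemize}
\item[(i)] If $\mS$ is stationary in $\bG$, then for all $R,r>0$
\[
|\{p\in B_R\mid d(p,\mS)<r\}|\ \le\ C\,r\,\sx(\mS\cap B_{R+2r}).
\]
\item[(ii)] If $\mS$ is stationary in $B_1$ and $x_1$ is a coordinate of the first layer, then
\[
\sup_{\mS\cap B_{1/2}}|x_1|^Q\ \le\ C\int_{\mS}|x_1|\,d\sx .
\]
\item[(iii)] If $\mS$ is compact and connected, with mean curvature at most $\La$, then $1\le C\La^{Q-1}\sx(\mS)$ and $\operatorname{diam}\mS\le C\La^{Q-2}\sx(\mS)$.
\end{itemize}
\end{cor}

We now return to the Bernstein problem. Write the points of $\Hn$ as $(z,t)$, with $z=(x,y)\in\R^{2n}$, and let $\W=\{x_1=0\}$ and $\omega=\sx(\W\cap B_1)$. The entire intrinsic $X_1$-graph of $\phi:\W\to\R$ is the set $\{w\circ(\phi(w)e_1,0)\mid w\in\W\}$. We consider hypersurfaces $\mS$ in $\Om$ which satisfy one of the following conditions:
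\begin{itemize}
\item[(a)] every integral line of $X_1$ meets $\mS$ at most once;
\item[(b)] $\sx(\mS\cap B_r(p))\le\frac32\,\omega\,r^{Q-1}$ whenever $p\in\mS$ and $B_r(p)\subset\Om$.
\end{itemize}

\begin{thrm}\label{T:flat}
Let $n\ge2$ and $0<\alpha<1$. There are $\eps_0,C>0$, depending only on $n$ and $\alpha$, with the following property. Let $\mS$ be an $H$-minimal hypersurface in $B_1\subset\Hn$ which satisfies \emph{(a)} or \emph{(b)}, and suppose that $|x_1|\le\eps\le\eps_0$ on $\mS$. Then every $p\in\mS\cap B_{1/2}$ is non-characteristic, and a horizontal unit normal $e(p)\in\R^{2n}$ at $p$ satisfies $|e(p)-e_1|\le C\eps$ and
\begin{equation}\label{flat}
|\langle z(q)-z(p),e(p)\rangle|\ \le\ C\,\eps\,d(p,q)^{1+\alpha}\qquad\text{for all }q\in\mS.
\end{equation}
\end{thrm}

In case (a) this is an interior gradient estimate for the intrinsic minimal surface equation. In case (b), together with Corollary \ref{C:area}(ii), it is an estimate of Allard type. The closest results known to us either assume a Euclidean Lipschitz bound \cite{CCM}, or concern minimizers \cite{Mo}, \cite{MV}.

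\begin{thrm}\label{T:bern}
Let $n\ge2$, and let $\mS$ be a nonempty $H$-minimal hypersurface in $\Hn$. Then $\mS$ is a vertical hyperplane in each of the following cases.
\begin{itemize}
\item[(i)] $\mS$ satisfies \emph{(a)} or \emph{(b)}, and $\displaystyle\liminf_{R\to\infty}R^{-1}\sup_{\mS\cap B_R}|x_1|<\eps_0$, where $\eps_0>0$ depends only on $n$.
\item[(ii)] $\mS$ is the entire $X_1$-graph of a function $\phi$ which is bounded from below and satisfies $|\phi(w)|\le A(1+d(0,w))$ for some $A$.
\end{itemize}
\end{thrm}

In $\HH$ the surfaces $x=y\,g(t)$, with $g'>0$ and $|g|\le\eps$, are non-planar entire $H$-minimal $X_1$-graphs \cite{DGNP1}. Hence (i) is false for $n=1$. In other words, the instability found in \cite{DGN} occurs arbitrarily close to a vertical plane in $\HH$, whereas for $n\ge2$ there are no non-planar entire minimal graphs near a hyperplane, stable or not. Some hypothesis such as (a) or (b) is needed, because the vertical cylinder over a catenoid of $\R^{2n}$ lies in a slab.

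We now describe the proofs. Section \ref{S:prelim} collects preliminary material, and Theorem \ref{T:area} is proved in Section \ref{S:area}. In Euclidean space one can avoid monotonicity by estimating the volume of a tube around $\mS$, as in \cite{HK}. For metric tubes in $\Hn$ the relevant Jacobian involves derivatives which the mean curvature does not control, see \cite{Ri}. We use instead the union of all small \emph{left} translates of $\mS$. Convolution by left translations is a familiar device for viscosity solutions, see \cite{Wa}. We show that the perimeter of this union is controlled by the area of $\mS$, and then we bound its volume by doubling the size of the translations repeatedly.

In Section \ref{S:harnack} we prove a Harnack inequality. The barrier is a potential, as in the growth lemma of Landis \cite{La}, which was adapted to the Heisenberg group in \cite{GT}. Its sign is used much as in \cite{Si}. The new point is to build the potential on the space of integral lines of a horizontal vector field, on which $\Hn$ acts by measure preserving maps. In Section \ref{S:bern} we deduce Theorems \ref{T:flat} and \ref{T:bern} by the compactness scheme of Savin \cite{Sa}. The limit equation is the one identified for minimizers by Monti \cite{Mo}.

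We close with two questions which this paper leaves open. We obtain no upper bound for the area at small scales in terms of the area at a large scale, and for this reason (b) is imposed on all balls. \emph{Is it enough to impose it on $B_1$?} Also, our Bernstein theorem needs either a small constant or a one-sided bound. \emph{For $n\ge2$, is every entire minimal intrinsic Lipschitz graph in $\Hn$ a vertical hyperplane?}

\section{\textbf{Preliminary material}}\label{S:prelim}

We refer to \cite{BLU} for Carnot groups and to \cite{DGN2} for the calculus on hypersurfaces. We identify $\bG$ with its Lie algebra $V_1\oplus\dots\oplus V_\kappa$ by the exponential map. Thus $g^{-1}=-g$, the one-parameter subgroups are the lines $s\mapsto sV$, and Lebesgue measure is bi-invariant. We fix a Euclidean norm $|\cdot|$ for which the layers are orthogonal. An orthonormal basis of $V_1$ gives left-invariant vector fields $X_j$, and $\nabh f=(X_jf)_j$. We let $d$ be the Carnot--Carath\'eodory distance and $\|p\|=d(0,p)$. On bounded sets $\|g\|\le C|g|^{1/\kappa}$. Since $g\mapsto p^{-1}\circ g\circ p$ is linear, it follows that
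\begin{equation}\label{displ}
d(p,g\circ p)\ \le\ C_1|g|^{1/\kappa}\qquad\text{for }p\in B_1,\ |g|\le1.
\end{equation}
The horizontal area is $d\sx=\big(\sum_j\langle X_j,\bn\rangle^2\big)^{1/2}d\sigma$, and a point is characteristic if this density vanishes there. The measure $\sx$ is left-invariant, and it is homogeneous of degree $Q-1$ under the dilations $\delta_r$. Definition \ref{D:mc} is left-invariant, and $\delta_r$ changes $\La$ into $\La/r$. The words Lipschitz and semiconcave always refer to the Euclidean structure.

\begin{lemma}\label{L:null}
If $u$ is locally semiconcave and its Euclidean gradient is nonzero almost everywhere, then $\nabh u\ne0$ almost everywhere.
\end{lemma}

\begin{proof}[\textbf{Proof}]
By Alexandrov's theorem, the Euclidean gradient of $u$ is approximately differentiable a.e., with symmetric differential. Hence $A(Bu)-B(Au)=[A,B]u$ a.e.\ for smooth vector fields $A,B$. If $Au=Bu=0$ on a measurable set, then their approximate differentials vanish a.e.\ on that set, and so does $[A,B]u$. The iterated commutators of the $X_j$ span the tangent space. Therefore the Euclidean gradient vanishes a.e.\ on $\{\nabh u=0\}$.
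\end{proof}

Let $V\in\bG$, and suppose that the curves $s\mapsto(sV)\circ F(m)$ are transversal to $\mS$ at $s=0$, for $m$ in an open set $M'\subset M$. Then $\Phi(s,m)=(sV)\circ F(m)$ is a local diffeomorphism on $\R\times M'$. If $\Phi$ maps an open set diffeomorphically onto $U\subset\bG$, we call the $s$-component $\tau\in C^2(U)$ of its inverse a \emph{translation function} of $\mS$. Its level sets are pieces of left translates of $\mS$. By Lemma \ref{L:null} we have $\nabh\tau\neq0$ a.e. It follows that the characteristic set of $\mS$ is $\sigma$-null, so that the derivative in Definition \ref{D:mc} exists.

\begin{lemma}\label{L:tau}
Let $\mS$ have mean curvature at most $\La$, let $\tau\in C^2(U)$ be a translation function, and put $\nu=\nabh\tau/|\nabh\tau|$. Then for every Lipschitz $\varphi$ with compact support in $U$,
\[
\Big|\int_U\langle\nu,\nabh\varphi\rangle\Big|\ \le\ \La\int_U|\varphi| .
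\]
\end{lemma}

\begin{proof}[\textbf{Proof}]
We use the coordinates $(s,m)$, in which left translation by $s'V$ is a shift of $s$. Hence the coefficients of the $X_j$ do not depend on $s$, and Lebesgue measure has the form $ds\,d\mu(m)$. Here $d\mu=|\langle\partial_s\Phi,\bn\rangle|\,d\sigma$. For $\zeta\in C^1_0(M')$, the hypersurface $s=\la\zeta(m)$ has area $\int|\nabh\tau-\la\nabh\zeta|\,d\mu$. It differs from $F+\la\zeta\,\partial_s\Phi$ by $O(\la^2)$ in $C^1$. Definition \ref{D:mc} therefore gives
\[
\Big|\int_{M'}\langle\nu,\nabh\zeta\rangle\,d\mu\Big|\ \le\ \La\int_{M'}|\zeta|\,d\mu .
\]
For $\varphi\in C^1_0(U)$ apply this to $\zeta=\varphi(s,\cdot)$ and integrate in $s$. The remaining part of $\langle\nu,\nabh\varphi\rangle$ is $|\nabh\tau|\,\partial_s\varphi$, whose integral in $s$ is zero. The Lipschitz case follows by approximation.
\end{proof}

In $\Hn$ we use the group law
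\[
(x,y,t)\circ(x',y',t')=\Big(x+x',\,y+y',\,t+t'+\tfrac12(\langle x,y'\rangle-\langle x',y\rangle)\Big).
\]
Thus $X_j=\partial_{x_j}-\frac{y_j}2\partial_t$ and $X_{n+j}=\partial_{y_j}+\frac{x_j}2\partial_t$ for $1\le j\le n$, and $Q=2n+2$. The unitary group $U(n)$ acts on $z$ by isometric automorphisms, and it is transitive on unit vectors. We call these maps rotations. For $v\in\R^{2n}$ and a unit vector $\nu\in\R^{2n}$ put
\[
\nabla^2f(p)(v,v)=\frac{d^2}{ds^2}f(p\circ(sv,0))\Big|_{s=0},\qquad
\Delta_\nu f=\operatorname{tr}\nabla^2f-\nabla^2f(\nu,\nu).
\]
At a non-characteristic point, a level set of $f$ has $\mathcal H=\Delta_\nu f/|\nabh f|$, where $\nu=\nabh f/|\nabh f|$. The next fact is known, see \cite{CHY}.

\begin{lemma}\label{L:remov}
In $\Hn$, $n\ge2$, every $H$-minimal hypersurface is stationary.
\end{lemma}

\begin{proof}[\textbf{Proof}]
Near a characteristic point $\mS$ is a graph $t=u(z)$. Its characteristic set $\Sigma$ is the zero set of $z\mapsto Du+\frac12(y,-x)$. The differential of this map has invertible antisymmetric part, hence rank at least $n$. So $\Sigma$ lies locally in a $C^1$ submanifold of dimension $n\le2n-2$, and there are cut-off functions equal to $1$ near $\Sigma$ with arbitrarily small $W^{1,1}$ norm. Now $\mV(\mX)$ is the integral of a linear expression in $\mX$ and $D\mX$ with locally bounded coefficients. It vanishes when $\mX$ is supported away from $\Sigma$. Hence it vanishes for all $\mX$.
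\end{proof}

\begin{lemma}\label{L:touch}
Let $\mS\subset\Hn$ be $H$-minimal, and let $f$ be $C^2$ near $p\in\mS$, with $\nabh f(p)\ne0$. If $f|_{\mS}$ has a local minimum at $p$, then $\Delta_\nu f(p)\ge0$, where $\nu=\nabh f(p)/|\nabh f(p)|$.
\end{lemma}

\begin{proof}[\textbf{Proof}]
Choose a defining function $f_0$ of a sheet of $\mS$ through $p$, normalized so that $df_0(p)=df(p)$. Then $p$ is non-characteristic and $\Delta_\nu f_0(p)=0$. The function $f-f_0$ has a critical point at $p$, and its Hessian there is nonnegative on $T_p\mS$. Taking the trace over the horizontal vectors orthogonal to $\nu$ gives the result.
\end{proof}

\section{\textbf{Proof of Theorem \ref{T:area}}}\label{S:area}

After a translation and a dilation we may assume that $p=0$, $r=1$ and $\La\le1$. We put $\mathcal A=\sx(\mS\cap B_1)$, which we may suppose finite. In this section $C$ and $c$ depend only on $\bG$.

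Let $Z=\mS\cap\oB_{7/8}$. This is a compact set of measure zero which contains the origin. Define
\[
D(p)\ =\ \min_{q\in Z}|p\circ q^{-1}| .
\]
The function $D$ is locally Lipschitz, and $\{D<\eps\}$ is the union of the left translates $g\circ Z$ with $|g|<\eps$. Fix $\eps_1\in(0,1)$ with $C_1\eps_1^{1/\kappa}<1/8$, and let
\[
U=\{p\in B_{3/4}\mid0<D(p)<\eps_1\}.
\]
We first show that the level sets of $D$ have mean curvature bounded on one side, in the sense of distributions.

\begin{prop}\label{P:super}
We have $\nabh D\ne0$ a.e.\ in $U$. With $\nu=\nabh D/|\nabh D|$, every Lipschitz $\varphi\ge0$ with compact support in $U$ satisfies
\begin{equation}\label{super}
\int_U\langle\nu,\nabh\varphi\rangle\ \ge\ -\int_U\varphi .
\end{equation}
\end{prop}

\begin{proof}[\textbf{Proof}]
Call a pair $(m,V)$, with $m\in M$ and $|V|=1$, a \emph{foot} of $p\in U$ if $F(m)\in Z$ and $p=(D(p)V)\circ F(m)$. By \eqref{displ}, $F(m)$ then lies in the open ball $B_{7/8}$. So the function $q\mapsto|p\circ q^{-1}|^2$, restricted to $\mS$, has a local minimum at $F(m)$. Along the curve $q=(sV)\circ F(m)$ this function equals $(D(p)-s)^2$, which has nonzero derivative at $s=0$. Hence this curve is transversal to $\mS$ at $m$.

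Fix $p_0\in U$ and a foot $(m_0,V_0)$ of $p_0$. By the implicit function theorem, for $(p,V)$ near $(p_0,V_0)$ the equation $p=(sV)\circ F(m)$ has exactly one solution $(s,m)$ near $(D(p_0),m_0)$. The function $s=\tau_V(p)$ is a translation function. It depends continuously on $V$, its $C^2$ norm is bounded uniformly in $V$, and $\tau_V\ge D$ if $|V|=1$.

Since $F$ is proper, the feet of $p_0$ form a compact set, and the feet of nearby points are close to this set. We cover it by finitely many of the neighborhoods just described. We obtain a Euclidean ball $U_0$ around $p_0$, and a family of translation functions bounded in $C^2(U_0)$, whose pointwise minimum is attained and equals $D$. In particular $D$ is semiconcave in $U_0$. At a point where $D$ is differentiable, its gradient agrees with that of some $\tau_V$, and so it is not zero. Lemma \ref{L:null} now gives $\nabh D\ne0$ a.e.

For a Lipschitz function $u$ on $U_0$ put $\mathcal F(u)=\int_{U_0}(|\nabh u|+u)$. Call $u$ a \emph{superminimizer} if $\mathcal F(u+\varphi)\ge\mathcal F(u)$ for all Lipschitz $\varphi\ge0$ with compact support in $U_0$. Each $\tau_V$ is a superminimizer, by Lemma \ref{L:tau} and the convexity of the norm.

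The minimum $u=\min\{\tau_1,\dots,\tau_k\}$ of finitely many superminimizers is again one. Indeed, let $u_0=u+\varphi$ and $u_i=\min\{u_{i-1},\tau_i\}$, so that $u_k=u$. The function $\max\{u_{i-1},\tau_i\}$ is at least $\tau_i$, and it equals $\tau_i$ outside the support of $\varphi$. Therefore
\[
\mathcal F(u_{i-1})-\mathcal F(u_i)\ =\ \mathcal F(\max\{u_{i-1},\tau_i\})-\mathcal F(\tau_i)\ \ge\ 0,
\]
and summing over $i$ gives $\mathcal F(u+\varphi)\ge\mathcal F(u)$.

By continuity in $V$, a countable subfamily of the $\tau_V$ has infimum $D$. So $D$ is the decreasing limit of finite minima. These are uniformly Lipschitz and uniformly semiconcave, and hence their gradients converge a.e.\ to that of $D$. By dominated convergence $D$ is a superminimizer. Since $\nabh D\ne0$ a.e., we may differentiate $\mathcal F(D+\la\varphi)$ at $\la=0^+$. This gives \eqref{super} for $\varphi$ supported in $U_0$. As \eqref{super} is linear in $\varphi$, a partition of unity completes the proof.
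\end{proof}

For $0<4\eps<\eps_1$ let
\[
u_\eps=\min\{1,(2-D/\eps)^+\}.
\]
This function equals $1$ where $D\le\eps$, and $0$ where $D\ge2\eps$. The next lemma is our substitute for the monotonicity formula.

\begin{lemma}\label{L:perim}
If $\psi\in C_0^\infty(B_{3/4})$ and $0\le\psi\le1$, then
\[
\int\psi\,|\nabh u_\eps|\ \le\ 4\mathcal A+\int_{\{D<2\eps\}}(|\nabh\psi|+\psi).
\]
\end{lemma}

\begin{proof}[\textbf{Proof}]
We first construct Lipschitz functions $0\le\eta_k\le1$ which vanish near $Z$, tend to $1$ a.e., and satisfy
\begin{equation}\label{eta}
\limsup_{k\to\infty}\int|\nabh\eta_k|\ \le\ 4\mathcal A .
\end{equation}
Cover the compact set $F^{-1}(Z)$ by finitely many open sets $M_i\subset M$ such that $F(M_i)=\{y=0\}$ in a $C^2$ chart $(m,y)$ of $\bG$. Choose nonnegative $\chi_i\in C^1_0(M_i)$ with $\sum\chi_i\le1$, and with $\sum\chi_i=1$ on $F^{-1}(Z)$. Let $b\in C_0^\infty(\R)$ satisfy $b\ge0$, $b(0)=1$ and $\int|b'|=2$. Put $\zeta_k=\sum_i\chi_i(m)\,b(ky)$, where each term is written in its own chart. By the coarea formula, the integral of the norm of the horizontal gradient of the $i$-th term tends to $2\int\chi_i\,d\sx$. Since $\zeta_k\ge1$ on $Z$, the functions $\eta_k=(1-2\zeta_k)^+$ have the required properties.

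Now $\varphi=\psi\,\eta_k\,u_\eps$ has compact support in $U$, and $\langle\nu,\nabh u_\eps\rangle=-|\nabh u_\eps|$. Thus \eqref{super} gives
\[
\int\psi\,\eta_k|\nabh u_\eps|\ \le\ \int|\nabh\eta_k|+\int u_\eps(|\nabh\psi|+\psi).
\]
Let $k\to\infty$ and use \eqref{eta}.
\end{proof}

We now pass from perimeter to volume. Write $v(\eps,r)=|\{D<\eps\}\cap B_r|$.

\begin{lemma}\label{L:double}
Let $0<4\eps<\eps_1$ and $\rho=C_1(4\eps)^{1/\kappa}$. If $r+4\sqrt\rho\le1/2$, then
\[
v(4\eps,r)\ \le\ (1+C\sqrt\rho)\,v(2\eps,r+4\sqrt\rho)+C\rho\,\mathcal A .
\]
\end{lemma}

\begin{proof}[\textbf{Proof}]
Left translations are uniformly bi-Lipschitz near the origin. So the Euclidean ball $\{|g|<4\eps\}$ is covered by at most $C$ sets $g_i\circ\{|g|<\eps\}$, with $|g_i|<4\eps$. If $2\eps\le D(p)<4\eps$, then $D(g_i^{-1}\circ p)<\eps$ for some $i$. For this $i$ we have $u_\eps(g_i^{-1}\circ p)=1$, while $u_\eps(p)=0$. Hence
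\begin{equation}\label{cover}
v(4\eps,r)-v(2\eps,r)\ \le\ \sum_i\int_{B_r}|u_\eps(g_i^{-1}\circ p)-u_\eps(p)|\,dp .
\end{equation}

To estimate the right-hand side, put
\[
O(p)=\frac1{|B_\rho|}\int_{B_{2\rho}}|u_\eps(p\circ h)-u_\eps(p)|\,dh .
\]
If $d(p,p')\le\rho$, then $B_\rho(p)\subset B_{2\rho}(p')$, and averaging over $B_\rho(p)$ gives $|u_\eps(p)-u_\eps(p')|\le O(p)+O(p')$. By \eqref{displ} this applies to $p'=g_i^{-1}\circ p$. Since left translations preserve measure, each integral in \eqref{cover} is at most $2\int_{B_{r+\rho}}O$.

For $h\in B_{2\rho}$, let $\gamma$ be a horizontal curve from $0$ to $h$ of length less than $2\rho$. We integrate $\nabh u_\eps$ along the curves $p\circ\gamma$, and use that right translations preserve measure. This gives
\[
\int_{B_{r+\rho}}O\ \le\ C\rho\int_{B_{r+3\rho}}|\nabh u_\eps| .
\]
Finally, apply Lemma \ref{L:perim} with a cut-off $\psi$ which equals $1$ on $B_{r+3\rho}$, is supported in $B_{r+4\sqrt\rho}$, and satisfies $|\nabh\psi|\le C/\sqrt\rho$.
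\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T:area}}]
Let $\eps_*\in(0,\eps_1)$ and $\rho_j=C_1(2^{-j}\eps_*)^{1/\kappa}$. We fix $\eps_*$, depending only on $\bG$, so that $4\sum_{j\ge0}\sqrt{\rho_j}\le1/4$. Put $r_0=1/4$, $r_{j+1}=r_j+4\sqrt{\rho_j}$, and $v_j=v(2^{-j}\eps_*,r_j)$. Lemma \ref{L:double} reads
\[
v_j\ \le\ (1+C\sqrt{\rho_j})\,v_{j+1}+C\rho_j\,\mathcal A .
\]
The product of the factors $1+C\sqrt{\rho_j}$ converges, and $v_j\to0$ because $|Z|=0$. Therefore $v_0\le C\mathcal A$. On the other hand $0\in Z$, so $D(p)\le|p|$, and
\[
v_0\ \ge\ |\{p\in B_{1/4}\mid|p|<\eps_*\}|\ =\ c .
\]
This proves \eqref{area}.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{C:area}}]
For (i), take a maximal $r$-separated subset $\{p_i\}$ of $\mS\cap B_{R+r}$. The balls $B_{r/2}(p_i)$ are disjoint, so \eqref{area} bounds their number by $Cr^{1-Q}\sx(\mS\cap B_{R+2r})$. The balls $B_{2r}(p_i)$ cover the set in question.

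For (ii), let $p\in\mS\cap B_{1/2}$ and $r=|x_1(p)|/2$. Then $|x_1|\ge r$ on $B_r(p)\subset B_1$, and \eqref{area} gives $cr^Q\le\int_\mS|x_1|\,d\sx$.

For (iii), note that $\La>0$, since otherwise \eqref{area} would hold for all $r$. Apply \eqref{area} with $r=1/\La$. By connectedness there are at least $\max\{1,\La\operatorname{diam}\mS/4\}$ disjoint balls of this radius centered on $\mS$.
\end{proof}

\section{\textbf{A Harnack inequality}}\label{S:harnack}

From now on we work in $\Hn$, $n\ge2$, and we put $N=Q-1=2n+1$. The normal subgroup $\W$ is isomorphic to $\mathbb H^{n-1}\times\R$. It is a Carnot group of homogeneous dimension $N$, and this is where the hypothesis $n\ge2$ enters. On $\W$ the measure $\sx$ is Lebesgue measure, which we denote by $|\cdot|$.

For $\xi\in\R^{2n}\setminus\{0\}$, a \emph{$\xi$-line} is a curve $s\mapsto p\circ(s\xi,0)$. In this section we fix $L\ge1$ and a vector $\xi$ with $\xi_1=1$ and $|\xi|\le L$. Constants depend only on $n$ and $L$. Each $\xi$-line meets $\W$ exactly once, at the point
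\[
\pi(p)=p\circ(-x_1(p)\xi,0).
\]
By the triangle inequality,
\begin{equation}\label{pi}
\|p\|-L|x_1(p)|\ \le\ \|\pi(p)\|\ \le\ (1+L)\|p\| .
\end{equation}

Left translations permute the $\xi$-lines. So $T_pw=\pi(p\circ w)$ defines an action of $\Hn$ on $\W$. For $p\in\W$ the map $T_p$ is a left translation, and for $p=(s\xi,0)$ it is the shear $w\mapsto p\circ w\circ p^{-1}$. Hence every $T_p$ preserves Lebesgue measure.

For $v\in\R^{2n}$, let $R_v$ be the vector field on $\W$ whose flow is $T_{(-sv,0)}$. It is divergence free, homogeneous of degree $-1$, and linear in $v$. Write $R_j=R_{e_j}$. The fields $R_2,\dots,R_{2n}$ are right-invariant on $\W$ and generate its Lie algebra. For a unit vector $\nu$ put
\[
\mathcal L_\nu=\sum_{i,j=1}^{2n}(\delta_{ij}-\nu_i\nu_j)R_iR_j .
\]
Thus $\mathcal L=\mathcal L_{e_1}$ is a right-invariant sub-Laplacian on $\W$.

\begin{lemma}\label{L:kernel}
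There are $\theta\in(0,1)$ and a positive function $\Gamma\in C^\infty(\W\setminus\{0\})$, homogeneous of degree $\frac32-N$, such that $\mathcal L_\nu\Gamma>0$ in $\W\setminus\{0\}$ whenever $|\nu-e_1|\le\theta$.
\end{lemma}

\begin{proof}[\textbf{Proof}]
The operator $\mathcal L$ is hypoelliptic. It has a positive fundamental solution $G$, with $\mathcal LG=-\delta_0$, which is smooth away from the origin and homogeneous of degree $2-N$, see \cite{Fo}, \cite{BLU}. Let $\varrho=(|z|^4+16t^2)^{1/4}$, and for $w\ne0$ put
\[
\Gamma_0(w)=\int_\W\big[G(w)-G(w\circ q^{-1})\big]\,\varrho(q)^{-N-\frac12}\,dq .
\]
The bracket is $O(\varrho(q))$ near $q=0$, integrable near $q=w$, and bounded at infinity. So the integral converges, locally uniformly in $w\ne0$, and $\Gamma_0$ is homogeneous of degree $\frac32-N$. By right invariance, $\mathcal L\Gamma_0=\varrho^{-N-1/2}$ in $\W\setminus\{0\}$ in the sense of distributions. In particular $\Gamma_0$ is smooth there.

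Let $a=(N-\frac32)/(N-2)>1$. Then $G^a$ is positive, it has the same degree as $\Gamma_0$, and $\mathcal LG^a\ge0$ away from the origin. For small $\delta>0$ the function $\Gamma=G^a+\delta\Gamma_0$ is therefore positive, and $\mathcal L\Gamma\ge\delta\varrho^{-N-1/2}$. Since $|R_iR_j\Gamma|\le C\varrho^{-N-1/2}$ by homogeneity, the strict inequality persists for $\nu$ near $e_1$.
\end{proof}

\begin{prop}\label{P:harnack}
There are $K\ge2$ and $\la_0,c\in(0,1)$ with the following property. Let $\mS$ be an $H$-minimal hypersurface in a neighborhood of $\oB_K$. Let $\ell=x_1+b$, with $0\le b\le\la_0$, and suppose that $\ell\ge0$ on $\mS\cap\oB_K$. For $0<\la\le\la_0$ put
\[
E=(\W\cap B_1)\setminus\pi\big(\mS\cap\oB_K\cap\{\ell\le\la\}\big).
\]
Then $\ell\ge c\,\la\,|E|$ on $\mS\cap B_1$.
\end{prop}

\begin{proof}[\textbf{Proof}]
We take $\la_0\le1/L$. The set $E$ is open in $\W$, and we may assume that it is not empty. Let $\chi\in C_0^\infty(E)$, with $0\le\chi\le1$ and $\mu=\int\chi>0$. Define a smooth function on $\Hn$ by
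\[
h(p)=\int_\W\chi(T_pw)\,\Gamma(w)\,dw=\int_\W\chi(w)\,\Gamma(\pi(p^{-1}\circ w))\,dw .
\]
Since the action preserves measure,
\begin{equation}\label{hflow}
h(p\circ(sv,0))=\int_\W\chi(T_pw)\,\Gamma(T_{(-sv,0)}w)\,dw .
\end{equation}
The function $R_j\Gamma$ is homogeneous of degree $\frac12-N$. It is therefore locally integrable, and it is also the distributional derivative of $\Gamma$. Hence $X_jh(p)=\int\chi(T_pw)R_j\Gamma(w)\,dw$. Both $\Gamma$ and $R_j\Gamma$ are integrable on the unit ball and bounded outside it, and $\int\chi\circ T_p\le\omega$. Consequently
\begin{equation}\label{h1}
h+|\nabh h|\ \le\ C_2\qquad\text{in }\Hn .
\end{equation}
If $\pi(p)\notin E$, then $\chi\circ T_p$ vanishes near the origin, because $T_p0=\pi(p)$. We may then differentiate \eqref{hflow} twice, and Lemma \ref{L:kernel} gives
\begin{equation}\label{h2}
\Delta_\nu h(p)=\int_\W\chi(T_pw)\,\mathcal L_\nu\Gamma(w)\,dw\ >\ 0\qquad\text{if }\pi(p)\notin E,\ |\nu-e_1|\le\theta .
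\end{equation}

Next we use \eqref{pi} in the second expression for $h$. If $p\in B_1$ and $w\in E$, then $\|\pi(p^{-1}\circ w)\|\le2(1+L)$. So $h\ge2c_1\mu$ on $B_1$, for some $c_1>0$. If $\|p\|=K$ and $|x_1(p)|\le\la_0$, then $\|\pi(p^{-1}\circ w)\|\ge K-2$. We fix $K$ so large that $h\le c_1\mu$ at all such points.

Let $\delta=\theta/(2C_2)$, and consider
\[
f=\ell-\delta\la\,(h-c_1\mu).
\]
We claim that $f\ge0$ on the compact set $\mS\cap\oB_K$. Suppose instead that $f$ has a negative minimum there, at a point $p$. Then $\ell(p)<\delta\la h(p)\le\la$. Hence $\pi(p)\notin E$ and $|x_1(p)|\le\la_0$. If $\|p\|=K$, then $h(p)\le c_1\mu$ and so $f(p)\ge0$. Therefore $p\in B_K$. By \eqref{h1} we have $|\nabh f(p)-e_1|\le\theta/2$, so the direction $\nu$ of $\nabh f(p)$ satisfies $|\nu-e_1|\le\theta$. Since $\nabla^2\ell=0$, \eqref{h2} gives $\Delta_\nu f(p)<0$. This contradicts Lemma \ref{L:touch}.

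The claim shows that $\ell\ge\delta\la c_1\mu$ on $\mS\cap B_1$. It remains to let $\mu$ tend to $|E|$.
\end{proof}

By translations, rotations and dilations, Proposition \ref{P:harnack} applies in any ball and to any vertical half-space. The only requirement is that the chosen family of lines be transversal to the boundary of the half-space, with the quantitative bound given by $L$.

\section{\textbf{Proof of Theorems \ref{T:flat} and \ref{T:bern}}}\label{S:bern}

Let $e\in\R^{2n}$ be a unit vector. We say that $\mS$ is \emph{$e$-simple} if it satisfies (b), or if there is a unit vector $\xi$, with $|\langle\xi,e\rangle|\ge1/2$, such that every $\xi$-line meets $\mS$ at most once. This property is preserved by left translations and dilations, and by rotating $\mS$ and $e$ together. We let $K,\la_0,c$ be the constants of Proposition \ref{P:harnack} for $L=2$. We decrease $\la_0$ so that $(1+\la_0)^N\le7/6$.

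\begin{lemma}\label{L:osc}
There is $\gamma\in(0,1)$, depending only on $n$, with the following property. Let $\mS$ be $H$-minimal and $e_1$-simple in a neighborhood of $\oB_K$, with $0\in\mS$. If the oscillation $o$ of $x_1$ on $\mS\cap\oB_K$ is at most $\la_0$, then its oscillation on $\mS\cap B_1$ is at most $\gamma o$.
\end{lemma}

\begin{proof}[\textbf{Proof}]
We may assume that $o>0$. Let $\ell=x_1-\min_{\mS\cap\oB_K}x_1$, $\ell'=o-\ell$ and $\la=o/3$. Proposition \ref{P:harnack} applies to $\ell$, and after the rotation $z\mapsto-z$ it applies to $\ell'$. Call $E$ and $E'$ the corresponding subsets of $\W\cap B_1$. Note that the sets $\{\ell\le\la\}$ and $\{\ell'\le\la\}$ are disjoint.

If every $\xi$-line meets $\mS$ at most once, we use these lines. Then $E\cup E'=\W\cap B_1$, and so $|E|+|E'|\ge\omega$.

If (b) holds, we use the $e_1$-lines. The Jacobian of $\pi|_\mS$ is $|\langle X_1,\bn\rangle|$, so $|\pi(A)|\le\sx(A)$ for Borel sets $A\subset\mS$. A point of $\mS\cap\oB_K$ which projects into $B_1$ lies in $B_{1+\la_0}$. Therefore
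\[
(\omega-|E|)+(\omega-|E'|)\ \le\ \sx(\mS\cap B_{1+\la_0})\ \le\ \tfrac74\,\omega .
\]

In both cases one of $E,E'$ has measure at least $\omega/8$. Hence one of $\ell,\ell'$ is at least $c\,\omega\,o/24$ on $\mS\cap B_1$.
\end{proof}

\begin{lemma}\label{L:improve}
For every $\alpha\in(0,1)$ there are $\rho\in(0,1/2)$ and $\eps_2,C>0$ with the following property. Let $\mS$ be $H$-minimal and $e$-simple in $B_1$, with $0\in\mS$, and suppose that $|\langle z,e\rangle|\le\eps\le\eps_2$ on $\mS$. Then there is a unit vector $e'$ such that $|e'-e|\le C\eps$ and
\[
|\langle z,e'\rangle|\ \le\ \rho^{1+\alpha}\eps\qquad\text{on }\mS\cap B_\rho .
\]
\end{lemma}

\begin{proof}[\textbf{Proof}]
After a rotation we may assume that $e=e_1$. In this proof $\pi$ is the projection along the $e_1$-lines. Put $r_0=1/(2K)$, and let $\Delta_\W=\sum_{j=2}^{2n}X_j^2$ be the left-invariant sub-Laplacian of $\W$. By hypoellipticity there is $C_3$ with the following property. If $\Delta_\W u=0$ and $|u|\le1$ in $\W\cap B_{r_0}$, and if $u(0)=0$, then for some $a\perp e_1$ with $|a|\le C_3$ we have
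\begin{equation}\label{taylor}
|u(w)-\langle a,z(w)\rangle|\ \le\ C_3\|w\|^2\qquad\text{for }\|w\|\le r_0/2 .
\end{equation}
Fix $\rho\le r_0/4$ with $4C_3\rho^2\le\rho^{1+\alpha}/2$, and let $C=2C_3$. Suppose that the lemma fails with these constants, for hypersurfaces $\mS_k$ and numbers $\eps_k\to0$.

\emph{Step 1: compactness.} We apply Lemma \ref{L:osc} repeatedly at a point $p\in\mS_k\cap\oB_{1/2}$, starting from the radius $1/4$ and decreasing the radius by a fixed factor each time. This is possible as long as the radius exceeds a fixed multiple of $\eps_k$. We obtain $\beta>0$ and $C'$, independent of $k$, such that
\begin{equation}\label{holder}
\frac{|x_1(p)-x_1(q)|}{\eps_k}\ \le\ C'\big(d(\pi(p),\pi(q))+\eps_k\big)^\beta,\qquad p,q\in\mS_k\cap\oB_{1/2}.
\end{equation}
Here we have used $d(p,q)\le d(\pi(p),\pi(q))+2\eps_k$.

Next apply Proposition \ref{P:harnack} to $\delta_{1/r_0}\mS_k$, with $b=\eps_k/r_0$ and $\la=\la_0$. For large $k$ we have $\ell\le\la_0$ on the whole hypersurface, and $\ell(0)=b\to0$. It follows that
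\[
\big|(\W\cap B_{r_0})\setminus\pi(\mS_k\cap\oB_{1/2})\big|\ \longrightarrow\ 0 .
\]
Thus the projections become dense in $\W\cap B_{r_0}$. By \eqref{holder} and the Arzel\`a--Ascoli argument, there is a continuous function $u$ on $\W\cap B_{r_0}$, with $|u|\le1$ and $u(0)=0$, such that along a subsequence
\begin{equation}\label{conv}
\sup\Big\{\Big|\frac{x_1(p)}{\eps_k}-u(\pi(p))\Big|\ :\ p\in\mS_k,\ \pi(p)\in B_{r_0}\Big\}\ \longrightarrow\ 0 .
\end{equation}

\emph{Step 2: the limit equation.} Let $\psi$ be smooth, and suppose that $u-\psi$ has a strict local minimum at $w_0$. By \eqref{conv} and the density of the projections, the restriction of $f_k=x_1-\eps_k\,\psi\circ\pi$ to $\mS_k$ has a local minimum at a point $p_k$, with $p_k\to w_0$. The direction $\nu_k$ of $\nabh f_k(p_k)$ tends to $e_1$. Lemma \ref{L:touch} gives $\Delta_{\nu_k}(\psi\circ\pi)(p_k)\le0$. In the limit,
\[
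\Delta_\W\psi(w_0)=\Delta_{e_1}(\psi\circ\pi)(w_0)\ \le\ 0 .
\]
In the same way $\Delta_\W\psi(w_0)\ge0$ at a strict local maximum. Adding $\pm|w-w_0|^4$ to $\psi$ removes the word strict.

By \cite{Bo}, every point of $\W$ has arbitrarily small neighborhoods in which the Dirichlet problem for $\Delta_\W$ is classically solvable for continuous data. Let $\tilde u$ be the solution in such a neighborhood with boundary values $u$. Since $\Delta_\W y_1^2=2$, for $\delta>0$ the function $u-\tilde u+\delta y_1^2$ has no interior maximum, and $u-\tilde u-\delta y_1^2$ has no interior minimum. Hence $u=\tilde u$. So $u$ is smooth and $\Delta_\W u=0$.

\emph{Step 3: conclusion.} Let $a$ be as in \eqref{taylor}. If $p\in\mS_k\cap B_\rho$, then $\|\pi(p)\|\le2\rho$. By \eqref{taylor} and \eqref{conv}, for large $k$,
\[
|\langle z(p),e_1-\eps_ka\rangle|\ \le\ \eps_k\big(4C_3\rho^2+o(1)\big)\ \le\ \rho^{1+\alpha}\eps_k .
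\]
Since $|e_1-\eps_ka|\ge1$, the vector $e'=(e_1-\eps_ka)/|e_1-\eps_ka|$ satisfies the conclusion of the lemma. This is a contradiction.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T:flat}}]
Let $p\in\mS\cap B_{1/2}$, and put $r_j=\rho^j/2$ and $e^{(0)}=e_1$. We construct unit vectors $e^{(j)}$ such that
\[
|\langle z-z(p),e^{(j)}\rangle|\ \le\ 4\eps\rho^{j\alpha}\,r_j\quad\text{on }\mS\cap B_{r_j}(p),\qquad
|e^{(j+1)}-e^{(j)}|\ \le\ 4C\eps\rho^{j\alpha}.
\]
The first inequality holds for $j=0$ by hypothesis. If $\eps_0$ is small, then $4\eps\le\eps_2$, and the second inequality keeps $\langle e^{(j)},e_1\rangle\ge1/2$ at every step. So $\mS$ is $e^{(j)}$-simple, and Lemma \ref{L:improve}, applied in $B_{r_j}(p)$, provides $e^{(j+1)}$. The vectors $e^{(j)}$ converge to a unit vector $e(p)$, with $|e^{(j)}-e(p)|\le C\eps\rho^{j\alpha}$ for a new constant $C$. This gives $|e(p)-e_1|\le C\eps$ and \eqref{flat}.

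Let $v$ be a horizontal vector tangent to $\mS$ at $p$, and let $q(s)$ be a $C^2$ curve in $\mS$ with $q(0)=p$ and velocity $v$. Then $p^{-1}\circ q(s)=(sv+O(s^2),O(s^2))$, so that $d(p,q(s))=O(|s|)$. Now \eqref{flat} gives $\langle v,e(p)\rangle=0$. Hence $p$ is non-characteristic, and $e(p)$ is a horizontal unit normal at $p$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T:bern}}]
(i) Let $\eps_0$ be the constant of Theorem \ref{T:flat} for $\alpha=1/2$, and fix $p\in\mS$. That theorem applies to $\delta_{1/R}\mS$ along a sequence $R\to\infty$. It gives unit vectors $e_R$ with
\[
|\langle z(q)-z(p),e_R\rangle|\ \le\ C\,R^{-1/2}\,d(p,q)^{3/2},\qquad q\in\mS\cap B_R .
\]
Passing to a convergent subsequence of the $e_R$, we see that $\mS$ lies in a vertical hyperplane. It is open and closed in this hyperplane, so the two coincide.

(ii) Let $\phi\ge-b_0$, with $b_0\ge0$. For $R\ge1$, the hypersurface $\mS_R=\delta_{1/R}\mS$ is the graph of $\phi_R=R^{-1}\phi\circ\delta_R$. We have $\phi_R\ge-b_0/R$ and $|\phi_R(w)|\le A(1+\|w\|)$. Let $\pi$ be the projection along the $e_1$-lines. Apply Proposition \ref{P:harnack} to $\mS_R$, with $b=b_0/R$, and evaluate $\ell$ at the point of $\mS_R$ above the origin. For $0<\la\le\la_0$ and large $R$ this gives
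\[
c\,\la\,\big|\{w\in\W\cap B_1\mid\phi_R(w)>\la\}\big|\ \le\ \frac{\phi(0)+b_0}{R}.
\]
By scaling, $\phi_R\to0$ in measure on every bounded subset of $\W$.

We claim that $\limsup_{R\to\infty}\sup_{\W\cap B_1}\phi_R\le0$. Otherwise there are $\delta>0$ and a sequence $R\to\infty$ along which this supremum exceeds $2\delta$. Let
\[
f=x_1-\eta\,\varrho^4\circ\pi ,
\]
where $\varrho^4=|z|^4+16t^2$, and $\eta>0$ is so small that $\eta\varrho^4\le\delta$ on $\W\cap B_1$. By the growth bound, $f$ attains its maximum on $\mS_R$ at a point $q_R$. These points stay in a fixed compact set, and $x_1(q_R)\ge f(q_R)\ge\delta$.

Since $X_1f\equiv1$, the direction $e_R$ of $\nabh f(q_R)$ satisfies $\langle e_R,e_1\rangle\ge1/L$, with $L$ independent of $R$. Let $K,\la_0,c$ now denote the constants of Proposition \ref{P:harnack} for this $L$. By Taylor's formula, for small $r>0$,
\[
\langle z-z(q_R),e_R\rangle\ \le\ C_4r^2\qquad\text{on }\mS_R\cap\oB_{Kr}(q_R),
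\]
with $C_4$ independent of $R$ and $r$. We translate $q_R$ to the origin, dilate by $1/r$, and rotate $-e_R$ to $e_1$. Then we apply Proposition \ref{P:harnack} with $b=C_4r$ and $\la=\la_0$, using the images of the original $e_1$-lines. Evaluating $\ell$ at the origin gives $c\la_0|E|\le C_4r$.

Fix $r$, independent of $R$, so small that this implies $|E|\le\omega/2$, and that $Kr\le\delta/2$. The flow of $X_1$ preserves volume. So the projection along its lines, from a vertical hyperplane with normal $e_R$ onto $\W$, multiplies $\sx$ by $\langle e_R,e_1\rangle$. Returning to the original coordinates, we obtain
\[
\big|\pi\big(\mS_R\cap\oB_{Kr}(q_R)\big)\big|\ \ge\ \frac{\omega\,r^N}{2L}.
\]
On this set $\phi_R\ge\delta/2$, and the set lies in a fixed bounded subset of $\W$. This contradicts the convergence in measure, and proves the claim.

Together with the lower bound on $\phi$, the claim shows that $\sup_{\mS\cap B_R}|x_1|=o(R)$. Part (i) now applies.
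\end{proof}

\begin{thebibliography}{DGNP2}

\bibitem[Al]{Al} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. \textbf{95} (1972), 417--491.

\bibitem[BSV]{BSV} V. Barone Adesi, F. Serra Cassano and D. Vittone, \emph{The Bernstein problem for intrinsic graphs in Heisenberg groups and calibrations}, Calc. Var. Partial Differential Equations \textbf{30} (2007), 17--49.

\bibitem[BLU]{BLU} A. Bonfiglioli, E. Lanconelli and F. Uguzzoni, \emph{Stratified Lie groups and potential theory for their sub-Laplacians}, Springer, 2007.

\bibitem[Bo]{Bo} J.-M. Bony, \emph{Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es}, Ann. Inst. Fourier \textbf{19} (1969), 277--304.

\bibitem[CCM]{CCM} L. Capogna, G. Citti and M. Manfredini, \emph{Smoothness of Lipschitz minimal intrinsic graphs in Heisenberg groups $\mathbb H^n$, $n>1$}, J. Reine Angew. Math. \textbf{648} (2010), 75--110.

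\bibitem[CHY]{CHY} J.-H. Cheng, J.-F. Hwang and P. Yang, \emph{Existence and uniqueness for $p$-area minimizers in the Heisenberg group}, Math. Ann. \textbf{337} (2007), 253--293.

\bibitem[DGN]{DGN} D. Danielli, N. Garofalo and D. M. Nhieu, \emph{A notable family of entire intrinsic minimal graphs in the Heisenberg group which are not perimeter minimizing}, Amer. J. Math. \textbf{130} (2008), 317--339.

\bibitem[DGN2]{DGN2} D. Danielli, N. Garofalo and D. M. Nhieu, \emph{Sub-Riemannian calculus on hypersurfaces in Carnot groups}, Adv. Math. \textbf{215} (2007), 292--378.

\bibitem[DGN3]{DGN3} D. Danielli, N. Garofalo and D. M. Nhieu, \emph{Sub-Riemannian calculus and monotonicity of the perimeter for graphical strips}, Math. Z. \textbf{265} (2010), 617--637.

\bibitem[DGNP1]{DGNP1} D. Danielli, N. Garofalo, D. M. Nhieu and S. D. Pauls, \emph{Instability of graphical strips and a positive answer to the Bernstein problem in the Heisenberg group $\mathbb H^1$}, J. Differential Geom. \textbf{81} (2009), 251--295.

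\bibitem[DGNP2]{DGNP2} D. Danielli, N. Garofalo, D. M. Nhieu and S. D. Pauls, \emph{The Bernstein problem for embedded surfaces in the Heisenberg group $\mathbb H^1$}, Indiana Univ. Math. J. \textbf{59} (2010), 563--594.

\bibitem[Fo]{Fo} G. B. Folland, \emph{Subelliptic estimates and function spaces on nilpotent Lie groups}, Ark. Mat. \textbf{13} (1975), 161--207.

\bibitem[GPV]{GPV} G. Giovannardi, A. Pinamonti and S. Verzellesi, \emph{Curvature estimates for minimal hypersurfaces in the Heisenberg group}, arXiv:2409.20359.

\bibitem[GV]{GV} G. Giovannardi and S. Verzellesi, \emph{The Bernstein problem in higher dimensional Heisenberg groups}, arXiv:2610.13913.

\bibitem[GT]{GT} C. E. Guti\'errez and F. Tournier, \emph{Harnack inequality for a degenerate elliptic equation}, Comm. Partial Differential Equations \textbf{36} (2011), 2103--2116.

\bibitem[HK]{HK} E. Heintze and H. Karcher, \emph{A general comparison theorem with applications to volume estimates for submanifolds}, Ann. Sci. \'Ecole Norm. Sup. \textbf{11} (1978), 451--470.

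\bibitem[HRR]{HRR} A. Hurtado, M. Ritor\'e and C. Rosales, \emph{The classification of complete stable area-stationary surfaces in the Heisenberg group $\mathbb H^1$}, Adv. Math. \textbf{224} (2010), 561--600.

\bibitem[La]{La} E. M. Landis, \emph{Second order equations of elliptic and parabolic type}, Amer. Math. Soc., 1998.

\bibitem[LR]{LR} G. P. Leonardi and S. Rigot, \emph{Isoperimetric sets on Carnot groups}, Houston J. Math. \textbf{29} (2003), 609--637.

\bibitem[Mf]{Mf} F. Montefalcone, \emph{Geometric inequalities in Carnot groups}, Pacific J. Math. \textbf{263} (2013), 171--206.

\bibitem[Mo]{Mo} R. Monti, \emph{Minimal surfaces and harmonic functions in the Heisenberg group}, Nonlinear Anal. \textbf{126} (2015), 378--393.

\bibitem[MV]{MV} R. Monti and D. Vittone, \emph{Height estimate and slicing formulas in the Heisenberg group}, Anal. PDE \textbf{8} (2015), 1421--1454.

\bibitem[Ri]{Ri} M. Ritor\'e, \emph{Tubular neighborhoods in the sub-Riemannian Heisenberg groups}, Adv. Calc. Var. \textbf{14} (2021), 1--36.

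\bibitem[Sa]{Sa} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations \textbf{32} (2007), 557--578.

\bibitem[Si]{Si} L. Silvestre, \emph{H\"older estimates for solutions of integro-differential equations like the fractional Laplace}, Indiana Univ. Math. J. \textbf{55} (2006), 1155--1174.

\bibitem[Wa]{Wa} C. Wang, \emph{The Aronsson equation for absolute minimizers of $L^\infty$-functionals associated with vector fields satisfying H\"ormander's condition}, Trans. Amer. Math. Soc. \textbf{359} (2007), 91--113.

\end{thebibliography}

\end{document}
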